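# Closed Bach-flat four-manifolds that are neither conformally Einstein nor half conformally flat

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Bach-flat metrics on closed four-manifolds that are not conformally Einstein, and not half conformally flat, on any open set. If $X$ is simply connected and is non-spin or has signature zero, such metrics exist with positive scalar curvature on $X\#n(S^2\times S^2)$ for all large $n$. We also construct them on closed manifolds that admit no Einstein metric and no half conformally flat metric.

## 1. Introduction

A metric on a four-manifold is *Bach-flat* if it is critical for the Weyl energy $\int|W|^2$. The two classical sources of such metrics are conformally Einstein metrics and half conformally flat metrics [Be, Ch. 4]. Call a Bach-flat metric **strict** if there is no nonempty open set on which it is of either kind.

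Tian and Viaclovsky [TV] developed a compactness theory for Bach-flat metrics and removed the singularities of limits in several special classes. Streets [St] extended the removal theorem to general Bach-flat metrics, and Ache and Viaclovsky [AV] found the optimal decay rate. It has remained open whether the general equation has any closed solutions that are not locally of the classical kinds. The best existence results I know are the following.

* **Half conformally flat metrics.** These exist on $m\mathbb{CP}^2$ [L1], and on $X\#n\overline{\mathbb{CP}}{}^2$ for every closed oriented $X$ and large $n$ (Taubes [Ta]).
* **Einstein metrics.** Positive Einstein metrics were recently found on infinitely many simply connected manifolds [Oz, LS, BL, CS]. They include $\#n(S^2\times S^2)$, and sums $p\mathbb{CP}^2\#q\overline{\mathbb{CP}}{}^2$ whose Euler characteristic is large compared with the signature (see [LL, Thm. 2.1]).
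* **Kähler metrics.** A compact Bach-flat Kähler surface is anti-self-dual or is conformally Einstein on a dense open set [De, L2].
* **Noncompact examples.** Strict examples exist on certain solvable Lie groups [AGS].
* **Gluing.** Gursky and Viaclovsky [GV2] constructed critical metrics of $\int|W|^2+t\int R^2$ on connected sums for certain $t\ne0$. For $t=0$ they found an obstruction, the pairing of the two Weyl tensors at the gluing points. Malchiodi and Malizia [MM] used this interaction to lower the Weyl energy.

To my knowledge, the following theorems give the first strict Bach-flat metrics on closed manifolds.

**Theorem A.** *Let $X$ be a closed, simply connected smooth four-manifold that is non-spin or has signature zero. For every sufficiently large $n$, the manifold $X\#n(S^2\times S^2)$ admits a strict Bach-flat metric of positive scalar curvature.*

By Lichnerowicz's theorem, the hypothesis on $X$ is necessary for positive scalar curvature. In view of the Einstein metrics above, the new point in Theorem A is strictness. On the manifolds of the next theorem, neither classical source is available.

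**Theorem B.** *For every sufficiently large $N$, the manifold*
$$2\mathbb{CP}^2\ \#\ 2\overline{\mathbb{CP}}{}^2\ \#\ N(S^2\times S^2)\ \#\ (3N-3)(S^1\times S^3)$$
*admits a strict Bach-flat metric of positive scalar curvature. It admits no Einstein metric and no half conformally flat metric.*

Multiplying any of these metrics by the square of a Green's function of the conformal Laplacian gives a strict, scalar-flat, asymptotically Euclidean Bach-flat space. It has finite $L^2$ curvature and satisfies the Sobolev inequality. So the class of spaces studied in [St, AV] also contains strict examples.

**The idea.** A single bubble is obstructed by the Weyl curvature of the background. We attach $N$ bubbles along a closed geodesic, with spacing $d\sim1/N$. A bubble of size $\lambda$ creates Weyl curvature of size $\lambda^2d^{-4}$ at its neighbours. When $\lambda\sim d^2$, this can cancel the obstruction. The sum of the background curvature and the curvature of the neighbours then violates the integrability condition for being conformally Einstein.

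Using the number of bubbles as the large parameter follows Wei–Yan [WY] and Kapouleas–Yang [KY]. The growing linearized solution on the bubble, and its obstruction, follow Biquard [Bi] and [GV2]. Sums of bubble tails over a group also appear in [MM].

## 2. Preliminaries

Our convention is that $R_{1212}$ is a sectional curvature. Inner products of tensors are full contractions, and $g_E$ is the Euclidean metric. TT means trace-free and divergence-free. A *gauge tensor* is one of the form $\mathcal L_Xg+\phi g$. We write $KX$ for the trace-free part of $\mathcal L_Xg$.

The Bach tensor is
$$B(g)_{ij}=\nabla^k\nabla^lW_{ikjl}+\tfrac12R^{kl}W_{ikjl},$$
and schematically $B=\tfrac12\Delta\mathrm{Ric}-\tfrac1{12}(\Delta R)g-\tfrac16\nabla^2R+\mathrm{Rm}*\mathrm{Rm}$. It is TT and conformally covariant. We will solve
$$F(g,Y,\phi):=B(g)+\mathcal L_Yg+\phi g=0. \tag{2.1}$$
On a closed manifold, $B(g)$ is $L^2$-orthogonal to gauge tensors. By approximation this holds for $g\in C^4$ and $Y\in C^1$. Thus (2.1) implies $B(g)=0$.

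Let $g$ be Bach-flat. The linearization $L_g$ of $B$ is formally self-adjoint and conformally covariant. It kills gauge tensors and takes TT values. The linearization of $F$ at $(g,0,0)$ is
$$\mathcal A_g(h,Y,\phi)=L_gh+\mathcal L_Yg+\phi g .$$
Linearizing the schematic formula for $B$ gives operators $D,D'$ such that
$$P_gh:=\mathcal A_g(h,Dh,D'h)=-\tfrac14\Delta^2h+\sum_{i=0}^2\nabla^i\mathrm{Rm}*\nabla^{2-i}h+\mathrm{Rm}*\mathrm{Rm}*h. \tag{2.2}$$
Here $Dh$ and $D'h$ are universal contractions of $\nabla^3h$ and $\nabla^4h$ that involve only $\operatorname{div}h$ and $\operatorname{tr}h$.

On a closed manifold, let $\mathcal H(g)$ be the finite-dimensional space of TT tensors in $\ker L_g$. Call $g$ *nondegenerate* if $\mathcal H(g)=0$. Equivalently, $\ker L_g$ consists of gauge tensors, so the condition is conformally invariant.

Write $(\operatorname{div}W)_{jkl}=\nabla^iW_{ijkl}$. Under $g\mapsto e^{2f}g$ this tensor changes by
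$$\operatorname{div}W\mapsto\operatorname{div}W+W(\nabla f,\cdot,\cdot,\cdot). \tag{2.3}$$

Let $W'(h)$ be the linearized Weyl tensor at $g_E$. Let $\tau_x$ be the reflection in $x^\perp$, and put $\tau=\tau_{e_1}$. A *quadratic tensor* is a symmetric 2-tensor on $\mathbb R^4$ whose coefficients are homogeneous quadratic polynomials.

**Lemma 2.1.** *For an algebraic Weyl tensor $W$, put*
$$(k_W)_{ij}=-\tfrac13W_{iajb}\,x^ax^b|x|^{-4}=\tfrac16W_{iajb}\,\partial_a\partial_b\log|x| .$$
*On $\mathbb R^4\setminus0$ the tensor $k=k_W$ is TT, $L_Ek=0$, and*
$$W'(k)=|x|^{-4}\tau_x^*W,\qquad \operatorname{div}W'(k)=2W'(k)(x/|x|^2,\cdot,\cdot,\cdot). \tag{2.4}$$
*Let $Q$ be a quadratic tensor, and let $\zeta$ be a smooth function that vanishes near $0$ and equals $1$ near infinity. Then*
$$\int_{\mathbb R^4}\langle L_E(\zeta Q),k\rangle=\frac{\pi^2}{6}\langle W,W'(Q)\rangle. \tag{2.5}$$

*Proof.* The second expression for $k$ shows that it is TT and biharmonic. So $L_Ek=0$ by (2.2).

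The inversion $y=x/|x|^2$ pulls back the metric $\delta_{ij}-\frac u3W_{iajb}y^ay^b$ to $|x|^{-4}(g_E+uk)$. Differentiating the conformal covariance of $W$, and (2.3), at $u=0$ gives (2.4).

The tensors $D(\zeta Q)$ and $D'(\zeta Q)$ have compact support in $\mathbb R^4\setminus0$. Since $k$ is TT, the integral in (2.5) equals $\frac14\int\langle\Delta^2((1-\zeta)Q),k\rangle$. Since $\Delta^2\log|x|=-8\pi^2\delta_0$, this is $-\frac{\pi^2}3W_{iajb}\partial_a\partial_bQ_{ij}$. Finally, $\langle W,W'(Q)\rangle=-2W_{iajb}\partial_a\partial_bQ_{ij}$. ∎

## 3. The gluing theorem

Fix $m\ge2$. Let $H=H_m\subset SO(4)$ be generated by $\operatorname{diag}(-1,-1,1,1)$, $\operatorname{diag}(-1,1,1,-1)$, and the rotation by $2\pi/m$ of the $(x_3,x_4)$-plane. Thus $H_2$ is the group of diagonal sign matrices of determinant one. Let $H'\subset H$ be the stabilizer of $e_1$. Directly from the generators:

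* $H'$ fixes no nonzero 2-form, and its fixed vectors are the multiples of $e_1$.
* $H$ fixes no nonzero vector. So the only $H$-invariant conformal Killing fields of $\mathbb R^4$ are the dilations.
* $H$-invariant 2-tensors are diagonal, and $H$-invariant 3-tensors involve only the indices $3,4$.

We make four assumptions.

**(G1) Symmetry.** $(M,g_0)$ is closed, connected and Bach-flat. The group $H$ acts isometrically, fixes a point $p$, and acts in the standard way in an orthonormal frame at $p$. There is a one-parameter group of isometries $T_u$ with $AT_uA^{-1}=T_{A_{11}u}$ for $A\in H$. The orbit $\mathcal C=\{T_up\}$ has velocity $e_1$ at $p$ and least period $\ell$, and $T_\ell\in H$.

We also fix an isometry $\vartheta$. Either $\vartheta=1$, or else $m=2$ and $\vartheta$ commutes with $T_u$ and fixes $p$ with differential $\operatorname{diag}(1,1,1,-1)$. Let $G$ be the compact group generated by $H$, $\vartheta$ and the $T_u$.

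**(G2) Deformations.** One of the following holds.

* *Rigid case:* $g_0$ is nondegenerate.
* *Family case:* $\vartheta=1$, and $g_0$ lies in a smooth family $g_s$ of $G$-invariant Bach-flat metrics for which $\mathcal C$ has length $\ell$. The TT part $\eta_s$ of $\partial_sg_s$ is nonzero for every $s$, and $\eta_0$ spans the $G$-invariant part of $\mathcal H(g_0)$.

The generator of $T_u$ has zero covariant derivative at $p$, because this derivative is an $H'$-invariant 2-form. So $\mathcal C$ is a geodesic, and $T_u$ acts along it by parallel transport. We use the Fermi coordinates $x=(x_1,x')\mapsto T_{x_1}\exp_p(0,x')$. In these coordinates $H$ and $\vartheta$ are linear, $T_u$ is a translation, and the metric is $g_E+O(|x'|^2)$.

In the family case we pull back by $G$-equivariant diffeomorphisms so that these coordinates are independent of $s$. This does not affect (G2). Let $U_s$ be the Weyl tensor of $g_s$ at $p$, and let $Q_s$ be the quadratic Taylor term of $g_s$. Then $W'(Q_s)=U_s$. In the rigid case, $s=0$ throughout.

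**(G3) The bubble.** $(Z,g_Z)$ is closed, connected, Bach-flat and nondegenerate. The group $H$ acts isometrically, fixes a point $z$, and acts in the standard way in an orthonormal frame at $z$. Let $W$ be the Weyl tensor at $z$ in this frame, and put $W_j=(\vartheta^j)^*W$ for $j\in\mathbb Z$.

**(G4) Balancing.** Put
$$a(s)=\langle W,U_s\rangle,\qquad c=\sum_{j\ne0}j^{-4}\langle W,\tau^*W_j\rangle .$$
We assume $a(0)<0<c$ and $U_0\notin\operatorname{span}\{\tau^*W_j\}$. In the family case we also assume $a'(0)=0$ and $a''(0)\ne0$.

**Theorem 3.1.** *Assume (G1)–(G4). Let $N$ be sufficiently large, and even if $\vartheta\ne1$. Then a connected sum $M_N$ of $M$ with $N$ copies of $Z$ admits a strict Bach-flat metric. If $M$ and $Z$ are oriented, the copies have the same orientation when $\vartheta=1$ and alternating orientations otherwise. If $g_0$ and $g_Z$ have positive Yamabe constants, the metric can be taken to have positive scalar curvature.*

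Sections 4–6 prove this theorem. Put
$$d=\ell/N,\qquad\lambda=d^2,\qquad p_j=T_{jd}\,p,\qquad G_N=\langle H,\vartheta T_d\rangle .$$
The group $G_N$ acts transitively on the $N$ points $p_j$, and the stabilizer of $p$ is $H$. Constants in $\lesssim$ and $O(\cdot)$ are independent of $N$ and of the parameters.

## 4. Linear theory

### 4.1 Norms

Put $S_r(h,Y,\phi)=(r^2h,r^{-4}Y,r^{-4}\phi)$ on triples, and $S_rf=r^{-2}f$ on values of $F$. Then $F\circ S_r=S_r\circ F$. We identify a metric or a metric variation $h$ with the triple $(h,0,0)$.

Each space below has a reference metric and a weight $\rho>0$. The balls $B(x,c_0\rho(x))$, rescaled by $\rho(x)^{-1}$, have uniformly bounded geometry. Fix $\alpha\in(0,1)$.

For a triple $w$, let $[w](x)$ be the $C^{4,\alpha}\times C^{1,\alpha}\times C^{0,\alpha}$ norm of $S_{1/\rho(x)}w$ on the rescaled ball. Define $[f](x)$ in the same way, using $C^{0,\alpha}$. Thus $[\,\cdot\,]$ controls $|h|$, $\rho^3|Y|$, $\rho^4|\phi|$ and $\rho^4|f|$. Put
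$$\|\cdot\|_\delta=\sup\rho^{-\delta}[\,\cdot\,].$$

The map $F$ is smooth on these local Hölder spaces. So if $[v]$ and $[v']$ are bounded, and the metric components of $v,v'$ are uniformly positive, then
$$[(DF_v-DF_{v'})w]\lesssim[v-v']\,[w]. \tag{4.1}$$

### 4.2 The bubble

After an invariant conformal change that equals $1$ to first order at $z$, we may assume $\mathrm{Ric}(z)=0$. Let $y$ be normal coordinates at $z$. Let $\Omega>0$ be an invariant function on $\hat Z=Z\setminus z$ that equals $|y|^{-2}$ near $z$, and put $\hat g=\Omega^2g_Z$. In the coordinates $x=y/|y|^2$,
$$\hat g=g_E+k+O(|x|^{-3}),\qquad k=k_W,$$
with the corresponding bounds on derivatives. Take $\rho=|x|$ on the end. Let $\chi_b$ be a radial cutoff that is supported far out on the end and equals $1$ near infinity. All tensors in this subsection are $H$-invariant.

We use two standard facts about weighted spaces on asymptotically Euclidean four-manifolds. "Growth $\gamma$" refers to the Hölder space of tensors of size $O(\rho^\gamma)$.

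1. For $\delta\notin\mathbb Z$, the operator $P=P_{\hat g}$ is Fredholm from growth $\delta$ to growth $\delta-4$. Its range is the annihilator of the kernel of $P^*$ in growth $-\delta$. That kernel does not change as $\delta$ varies between consecutive integers [LMc].
2. For $-2<\gamma<0$, the operator $\operatorname{div}K$ is an isomorphism from growth $\gamma$ to growth $\gamma-2$ [Ma].

**Lemma 4.1.** *There is a smooth compactly supported tensor $\sigma$ with the following properties.*

*(a) For $1<\delta<2$, the map $(w,\mu)\mapsto\mathcal A_{\hat g}w-\mu\sigma$, where $\mu\in\mathbb R$, has a bounded right inverse for $\|\cdot\|_\delta$.*

*(b) For every quadratic tensor $Q$ there is a smooth triple $V_Q$, linear in $Q$, such that*
$$\|V_Q-\chi_bQ\|_{9/8}<\infty,\qquad\mathcal A_{\hat g}V_Q=\langle W,W'(Q)\rangle\,\sigma .$$
*The last two components of $V_Q$ are $\langle W,W'(Q)\rangle$ times a fixed pair.*

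*Proof.* **A cokernel element.** We have $K(\chi_b\,x\cdot\partial)=-2k+O(\rho^{-3})$. Its divergence is $O(\rho^{-4})$, since $k$ is TT for $g_E$. By fact 2 there is a vector field $X_*=x\cdot\partial+O(\rho^{-3/2})$ with $\operatorname{div}KX_*=0$. Then
$$\xi:=-\tfrac12KX_*=k+O(\rho^{-5/2})$$
is nonzero, TT, and killed by $L_{\hat g}$. For $\delta<2$, integration by parts shows that $\xi$ annihilates the range of $\mathcal A_{\hat g}$.

**Uniqueness.** Let $\xi'$ be a TT solution of $L_{\hat g}\xi'=0$ of growth $-\delta$, where $1<\delta<2$. Then $\eta=\Omega^{-2}\xi'$ is $O(|y|^\delta)$ and lies in $C^{1,\delta-1}(Z)$. It solves $L_{g_Z}\eta=0$ as a distribution on $Z$, because cutting off a test tensor at radius $r$ produces an error $O(r^\delta)$.

Write $\eta=KX+\eta^{TT}$, with $X\in C^{2,\delta-1}$ invariant. By (2.2), $\eta^{TT}$ is smooth. It therefore vanishes by nondegeneracy.

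Since $KX=O(|y|^\delta)$, the second-order Taylor polynomial of $X$ at $z$ is an invariant Euclidean conformal Killing field. It is therefore a dilation. Returning to the coordinates $x$, we find that $X$ minus a multiple of $X_*$ is $O(\rho^{1-\delta})$. This difference is killed by $\operatorname{div}K$ for $\hat g$, so it vanishes by fact 2. Hence $\xi'\in\mathbb R\xi$.

**Proof of (a).** Let $\mathcal K$ be the kernel of $P^*$ in growth $-\delta$. An element of $\mathcal K$ that annihilates $\mathcal A_{\hat g}(C_c^\infty)$ is TT and is killed by $L_{\hat g}$. So it is a multiple of $\xi$.

Since $\mathcal K$ is finite-dimensional, every $f$ with $\int\langle f,\xi\rangle=0$ can be written as $Ph+\mathcal A_{\hat g}w_0$. Here $w_0$ lies in a fixed finite-dimensional space of smooth compactly supported triples, and $h$ is smooth if $f$ is. Choosing $\sigma$ with $\int\langle\sigma,\xi\rangle=\pi^2/6$ gives (a).

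**Proof of (b).** Since $L_EQ=0$, we have $L_{\hat g}(\chi_bQ)=O(\rho^{-4})$. Since $L_{\hat g}\xi=0$, the integral $\int\langle L_{\hat g}(\chi_b(x/r)Q),\xi\rangle$ is independent of $r\ge1$. Rescale and let $r\to\infty$. By (2.5), the integral equals $\frac{\pi^2}6\langle W,W'(Q)\rangle$.

So $\langle W,W'(Q)\rangle\sigma-L_{\hat g}(\chi_bQ)$ has a smooth preimage with finite $\|\cdot\|_{9/8}$ norm. Adding $\chi_bQ$ to it gives $V_Q=(h,Y,\phi)$.

Suppose $\langle W,W'(Q)\rangle=0$. Then $\mathcal L_Y\hat g+\phi\hat g=-L_{\hat g}h$ is TT, and $Y=O(\rho^{-15/8})$. Fact 2 gives $Y=0$, and then $\phi=0$. The last assertion follows by linearity. ∎

### 4.3 The base

**From now on $\delta=5/4$.** On $M\setminus\{p_j\}$, let $\rho$ be the coordinate distance to the nearest $p_j$ in a fixed tube about $\mathcal C$, and let $\rho$ be comparable to $1$ elsewhere. Let $\chi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. In the family case put
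$$\zeta=1-\chi(8\rho/d),\qquad\psi_s=\zeta\,\partial_sg_s .$$
Note that $\partial_sg_s=O(|x'|^2)$, and that $\int\langle\psi_s,\eta_s\rangle\to\|\eta_s\|_{L^2}^2$ as $N\to\infty$. In the rigid case, all terms involving $\psi_s$ or $\nu$ are omitted.

**Lemma 4.2.** *On $G_N$-invariant tensors, the map $(w,\nu)\mapsto\mathcal A_{g_0}w-\nu\psi_0$ has a right inverse for $\|\cdot\|_\delta$ whose norm is bounded independently of large $N$.*

*Proof.* Let $\|f\|_\delta\le1$. The curve $\mathcal C$ has codimension $3$, and $4-\delta<3$. Hence, for all $x$ and $r$,
$$\int_{B(x,r)}\rho^{\delta-4}\lesssim\int_{B(x,r)}\operatorname{dist}(\cdot,\mathcal C)^{\delta-4}\lesssim r^\delta. \tag{4.2}$$
For large $N$, the $G_N$-invariant elements of the finite-dimensional space $\mathcal H(g_0)$ are $G$-invariant. After adding a bounded multiple of $\psi_0$ to $f$, we may therefore assume $f\perp\mathcal H(g_0)$.

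Let $\Gamma$ be the generalized inverse of $P=P_{g_0}$ on $M$. Then $f=P\Gamma f+\Pi f$, where $\Pi$ is the orthogonal projection onto $\ker P^*$. On smooth triples, the range of $\mathcal A_{g_0}$ contains that of $P$ and has orthogonal complement $\mathcal H(g_0)$. So $\Pi f=\mathcal A_{g_0}w_0$, where $w_0$ depends linearly on $f$ and is bounded in every $C^k$. Put
$$(h,Y,\phi)=(\Gamma f,D\Gamma f,D'\Gamma f)+w_0$$
and average over $G_N$.

The operator $\Gamma$ is pseudodifferential of order $-4$. Its kernel is $O(1+|\log\operatorname{dist}|)$, and the $i$-th derivatives of the kernel are $O(\operatorname{dist}^{-i})$. Split the integral defining $\Gamma f(x)$ into $B(x,c_0\rho(x))$ and dyadic shells, and apply (4.2). Since $1<\delta<2$, this gives $\Gamma f\in C^1(M)$ and
$$|\Gamma f|+|\nabla\Gamma f|\lesssim1,\qquad|\nabla^2\Gamma f|\lesssim\rho^{\delta-2}.$$
So $\Gamma f$ differs by $O(\rho^\delta)$ from its first-order Taylor polynomial at the nearest $p_j$. Rescaled Schauder estimates give the same bound in $[\,\cdot\,]$. It follows that $\|(0,Y,\phi)\|_\delta\lesssim1$.

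It remains to remove the 1-jets of $h$ at the $p_j$. By $H$-invariance, the 1-jet at $p$ is a diagonal constant $A$ plus a linear term involving only $x_3,x_4,dx_3,dx_4$. Every symmetric tensor on $\mathbb R^3$ with affine coefficients is a Lie derivative of the flat metric. So this jet equals $A_{11}g_E+\mathcal L_Xg_E$, where $X$ is an invariant polynomial vector field of degree at most two on the $x'$-space, with $X(0)=0$.

Cut $X$ off at a fixed distance from $\mathcal C$. The gauge tensor $\gamma=A_{11}g_0+\mathcal L_Xg_0$ is $G$-invariant and bounded in every $C^k$. It has the same 1-jet as $h$ at every $p_j$. Therefore $\|h-\gamma\|_\delta\lesssim1$. Since $L_{g_0}\gamma=0$, the triple $(h-\gamma,Y,\phi)$ is the required solution. ∎

## 5. Construction of the metrics

### 5.1 The approximate solution

Put
$$b(t,s)=a(s)+ct,\qquad t_*=-a(0)/c>0 .$$
The parameters $(t,s)$ range over a small fixed neighbourhood of $(t_*,0)$.

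Choose equivariant diffeomorphisms $\Phi_t$ of $\hat Z$, smooth in $t$, that equal $x\mapsto t^{-1/2}x$ for $|x|\ge R_0$. Put
$$\hat g_t=t\,\Phi_t^*\hat g,\qquad V_{Q,t}=t\,S_{\sqrt t}\Phi_t^*V_Q,\qquad\sigma_t=t\,S_{\sqrt t}\Phi_t^*\sigma .$$
Then $\hat g_t=g_E+tk+O(|x|^{-3})$, and Lemma 4.1 holds for these objects. We take $\chi_b$ supported in $\{|x|>R_0\}$.

Remove the balls $\{\rho<R_0\lambda\}$ from $M$. At $p$, attach $\hat Z\setminus\{|\hat x|>R_0\}$ by $x=\lambda\hat x$, where $\hat x$ now denotes the coordinate on the end of $\hat Z$. Transport this by $G_N$ to the other $p_j$. The result is a $G_N$-manifold $M_N$, independent of $(t,s)$, with the topology stated in Theorem 3.1.

Extend $\rho$ to each bubble as $\lambda$ times the weight of $\hat Z$. As reference metric, interpolate between $S_\lambda\hat g_{t_*}$ and $g_0$ where $\rho\sim d$. Let $\sigma_t^N$ be the sum of the $N$ copies of $S_\lambda\sigma_t$. All tensors on $M_N$ will be $G_N$-invariant, so near the bubbles it suffices to work at $p$.

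**The outer metric.** Put $k_j=k_{W_j}$ and
$$\Theta(x)=\sum_{j\in\mathbb Z}k_j(x-je_1)-\sum_{j\ne0}k_j(je_1).$$
The series converge absolutely, and $L_E\Theta=0$ away from $\mathbb Ze_1$. Since $k_j$ is even and $k_{-j}=k_j$, the difference $\Theta-k$ is smooth and even for $|x|<1$. Thus $\Theta=k+q+O(|x|^4)$ for a quadratic tensor $q$. By (2.4),
$$W'(q)=\sum_{j\ne0}j^{-4}\tau^*W_j .$$

For a fixed small $r_0$, define, in components,
$$g_{\rm out}=g_s+t\,d^2\,\chi(|x'|/r_0)\,\Theta(x/d).$$
Summing the series gives $[g_{\rm out}-g_s]\lesssim\lambda^2\rho^{-2}+d^2$. We also have $[g_s-g_E]\lesssim\rho^2$ in the tube, and the cutoff varies only where $\rho\sim1$. So (4.1) gives
$$[F(g_{\rm out})]\lesssim d^2\rho^2\qquad\text{for }\rho\ge d/16. \tag{5.1}$$

For $|x|\le d/4$, write
$$g_{\rm out}=g_E+t\lambda^2k+Q+\mathcal R,\qquad Q=Q_s+tq .$$
The remainder $\mathcal R$ is the sum of the Taylor remainder of $g_s$ and an exact solution of $L_E$. Therefore
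$$\langle W,W'(Q)\rangle=b(t,s),\qquad[\mathcal R]\lesssim\rho^3+d^{-2}\rho^4,\qquad[L_E\mathcal R]\lesssim\rho^4 .$$

**The inner triple.** On $\{\rho\le d/4\}$ put
$$v_{\rm in}=S_\lambda\big(\hat g_t+\lambda^2V_{Q,t}\big)+\chi_b\mathcal R .$$
Then $[v_{\rm in}-S_\lambda\hat g_t]\lesssim\rho^2$. Expand $F$ about $S_\lambda\hat g_t$, using (4.1), Lemma 4.1(b), and $\lambda\lesssim\rho\lesssim d$. This gives
$$[F(v_{\rm in})-\lambda^2b\,\sigma_t^N]\lesssim\rho^4+\lambda^2\rho^{-2}[\mathcal R]\lesssim d^2\rho^2. \tag{5.2}$$

**Matching.** Where $\rho\sim d$, the terms $t\lambda^2k$, $Q$ and $\mathcal R$ occur in both $v_{\rm in}$ and $g_{\rm out}$. Only the remainders of $\hat g_t$ and $V_{Q,t}$ are left, so there
$$[v_{\rm in}-g_{\rm out}]\lesssim(\lambda/d)^3+\lambda^2(d/\lambda)^{9/8}\lesssim d^{23/8}. \tag{5.3}$$
Define
$$v=v_{t,s}=\chi(16\rho/d)\,v_{\rm in}+\big(1-\chi(16\rho/d)\big)\,g_{\rm out},\qquad\varepsilon=d^{13/8}.$$
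By (5.1)–(5.3),
$$\|F(v)-\lambda^2b\,\sigma_t^N\|_\delta\lesssim\varepsilon. \tag{5.4}$$
We also have
$$[v-g_s]\lesssim\lambda^2\rho^{-2}+d^2\quad(\rho\ge R_0\lambda),\qquad[v-S_\lambda\hat g_t]\lesssim\rho^2\quad(\rho\le d/16). \tag{5.5}$$

### 5.2 Reduction to at most two equations

**Lemma 5.1.** *For $(t,s)$ in a fixed neighbourhood of $(t_*,0)$ and for large $N$, the operator*
$$\mathcal D_{t,s}(w,\mu,\nu)=DF_vw-\lambda^\delta\mu\,\sigma_t^N-\nu\psi_s$$
*has a right inverse for $\|\cdot\|_\delta$ that is uniformly bounded and continuous in $(t,s)$.*

*Proof.* Split $f=f_{\rm in}+f_{\rm out}$, where $f_{\rm in}=\chi(\rho/d^{3/2})f$. Apply Lemma 4.1(a) for $\hat g_{t_*}$, rescaled by $S_\lambda$, to $f_{\rm in}$. Apply Lemma 4.2 to $f_{\rm out}$. This gives $(w_{\rm in},\mu)$ and $(w_{\rm out},\nu)$, of norm $\lesssim\|f\|_\delta$. The factor $\lambda^\delta$ in $\mathcal D$ accounts for the rescaling of the weight.

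Choose cutoffs that are fixed functions of $\log\rho/\log d$, as follows.

* $\chi_{\rm in}$ equals $1$ on $\{\rho\le2d^{3/2}\}$ and is supported in $\{\rho\le d^{5/4}\}$.
* $\chi_{\rm out}$ equals $1$ on $\{\rho\ge d^{3/2}\}$ and is supported in $\{\rho\ge d^{7/4}\}$.

Their derivatives of order $i\ge1$ are $O(\rho^{-i}/|\log d|)$. Put $\mathcal Gf=(\chi_{\rm in}w_{\rm in}+\chi_{\rm out}w_{\rm out},\mu,\nu)$. By (4.1) and (5.5),
$$\|\mathcal D_{t,s}\mathcal G-1\|\lesssim|\log d|^{-1}+d^{1/2}+|t-t_*|+|s| .$$
So $\mathcal G(\mathcal D_{t,s}\mathcal G)^{-1}$ is the required right inverse. ∎

Let $\mathcal N(w)=F(v+w)-F(v)-DF_vw$. Since $\rho$ is bounded, (4.1) gives, for small $w$ and $w'$,
$$\|\mathcal N(w)-\mathcal N(w')\|_\delta\lesssim(\|w\|_\delta+\|w'\|_\delta)\,\|w-w'\|_\delta .$$
By (5.4), Lemma 5.1 and the contraction principle, there are $(w,\mu,\nu)$, continuous in $(t,s)$, with $\|w\|_\delta+|\mu|+|\nu|\lesssim\varepsilon$ and the following property. The triple $(g,Y,\phi)=v+w$ satisfies
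$$F(g,Y,\phi)=\lambda^2\beta\,\sigma_t^N+\nu\psi_s,\qquad\beta:=b+\lambda^{\delta-2}\mu=b(t,s)+O(d^{1/8}). \tag{5.6}$$

Fix $t_-<t_*<t_+$ close to $t_*$. In the rigid case, $\beta(t_-)<0<\beta(t_+)$ for large $N$. At a zero of $\beta$, the metric $g$ is Bach-flat.

### 5.3 The family case

**Lemma 5.2.** *Fix $s$. Uniformly over the $t\in[t_-,t_+]$ for which $\beta(t,s)=0$,*
$$\nu\big(\|\eta_s\|_{L^2}^2+o(1)\big)=d^3\Big(\frac{\pi^2}6\,\ell\,t\,a'(s)+o(1)\Big).$$

*Proof.* When $\beta=0$ we have $\lambda^2|b|\lesssim\varepsilon\lambda^\delta$. By the last assertion of Lemma 4.1(b), the last two components of $v$ are then bounded by
$$C\varepsilon\lambda^\delta(\rho/\lambda)^{9/8}\lesssim\varepsilon\rho^\delta .$$
Together with (5.6), this gives
$$[(0,Y,\phi)]+[B(g)]\lesssim\varepsilon\rho^\delta .$$

Extend $\chi_b$ by $1$ to the rest of $M$. On its support, $[g-g_s]\lesssim\theta:=\lambda^2\rho^{-2}+\varepsilon$. Where $\chi_b$ varies, $\theta$ is comparable to $1$. By (4.2), and by integrating around each $p_j$,
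$$\int_{\rho\ge R_0\lambda}\varepsilon\rho^{\delta-4}\theta\lesssim\varepsilon N\lambda^\delta+\varepsilon^2\lesssim d^{25/8}=o(d^3). \tag{5.7}$$

Pair (5.6) with $\chi_b\eta_s$ in $L^2(g)$. The right side gives $\nu(\|\eta_s\|_{L^2}^2+o(1))$. We treat the left side in three steps.

*The gauge terms.* Since $\eta_s$ is TT for $g_s$,
$$\rho\,|\operatorname{div}_g(\chi_b\eta_s)|+|\operatorname{tr}_g(\chi_b\eta_s)|\lesssim\theta .$$
After integrating by parts, (5.7) shows that $\mathcal L_Yg+\phi g$ contributes $o(d^3)$.

*Replacing $\eta_s$ by $\psi_s$.* Write $\eta_s=\partial_sg_s-\mathcal L_Xg_s-\phi_0g_s$, with $X$ and $\phi_0$ smooth and $G$-invariant. Invariance forces $X$ to vanish on $\mathcal C$, so $|X|\lesssim\rho$. Hence
$$\chi_b\eta_s=\psi_s-\mathcal L_{\chi_bX}g-\chi_b\phi_0g+O(\theta).$$
The tensor $B(g)$ is orthogonal to the gauge tensors of $g$. By (5.7), the left side is therefore $\int\langle B(g),\psi_s\rangle+o(d^3)$.

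*The main term.* On the support of $\psi_s$, the tensor $h=g-g_s$ satisfies $[h]\lesssim\varepsilon$, and $|\psi_s|\lesssim\rho^2$. So
$$\int\langle B(g),\psi_s\rangle=\int\langle h,L_{g_s}\psi_s\rangle+O\Big(\varepsilon^2\int\rho^{-2}\Big),$$
and the error is $o(d^3)$.

Since $L_{g_s}\partial_sg_s=0$, the first integrand on the right is supported in the $N$ annuli $d/8\le\rho\le d/4$. Rescale these by $d^{-1}$. Each contributes
$$d^4\Big(t\int\langle\Theta,L_E(\zeta\,\partial_sQ_s)\rangle+o(1)\Big).$$
The smooth solution $\Theta-k$ contributes nothing. Indeed, $L_E(\zeta\,\partial_sQ_s)=L_E((\zeta-1)\partial_sQ_s)$, and $(\zeta-1)\partial_sQ_s$ has compact support in the unit ball. By (2.5), $k$ contributes $\frac{\pi^2}6a'(s)$ to the integral. Finally, $Nd^4=\ell d^3$. ∎

Fix $s_-<0<s_+$ so close to $0$ that $a'(s_-)a'(s_+)<0$ and that $b(t_-,s)<0<b(t_+,s)$ for all $s\in[s_-,s_+]$. Let $N$ be large. Then $\beta$ has opposite signs on the sides $t=t_\pm$ of the rectangle $[t_-,t_+]\times[s_-,s_+]$.

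By Lemma 5.2, $\nu$ has the sign of $a'(s_\pm)$ at the zeros of $\beta$ on the sides $s=s_\pm$. By compactness, for a large constant $\Lambda$ the function $\nu+\Lambda\beta^2a'(s)$ has that sign along the whole of those sides. The Poincaré–Miranda theorem gives a common zero of this function and $\beta$. At that point $\beta=\nu=0$, so $g$ is Bach-flat.

## 6. Properties of the solutions

### 6.1 Regularity

So far $g\in C^{4,\alpha}$. On small balls, solve the linear equation $-6\Delta u+Ru=0$ with $u>0$. The metric $u^2g$ is scalar-flat and is $C^{4,\alpha}$ in harmonic coordinates [DK]. In these coordinates the Bach equation, $\Delta\mathrm{Ric}=\mathrm{Rm}*\mathrm{Rm}$, is an analytic elliptic system for the metric. So $u^2g$ is real-analytic [Mo].

The ratio of two such conformal factors is harmonic for one of the two metrics, and hence analytic. It follows that the harmonic charts are analytically related. The conformal class is therefore real-analytic for an atlas that is $C^5$-compatible with the original one. This does not change the diffeomorphism type of $M_N$.

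### 6.2 Strictness

Every algebraic Weyl tensor in dimension four satisfies
$$\mathcal W_{iabc}\mathcal W^{jabc}=\tfrac14|\mathcal W|^2\delta_i^j. \tag{6.1}$$
For a field $\mathcal W$ of such tensors, put
$$\mathcal T_{jkl}=|\mathcal W|^2(\operatorname{div}\mathcal W)_{jkl}-4\,\mathcal W_{ijkl}\,\mathcal W^{iabc}(\operatorname{div}\mathcal W)_{abc}.$$
Where $\mathcal W\ne0$, (6.1) shows that $\mathcal T=0$ if and only if $\operatorname{div}\mathcal W=\mathcal W(V,\cdot,\cdot,\cdot)$ for some vector $V$. Such a $V$ is unique. For the Weyl tensor of a metric, (2.3) shows that $\mathcal T$ is conformally covariant. It vanishes wherever the metric is conformally Einstein.

Suppose our metrics fail to be strict for a sequence $N\to\infty$. By analyticity, either $\mathcal T\equiv0$ or $|W^+|^2|W^-|^2\equiv0$ on all of $M_N$. Pass to a subsequence on which the same alternative holds and the parameters converge to some $(t,s)$.

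By (5.3) and the bound on $w$, in the coordinates $x/d$ we have
$$d^{-2}g=g_E+d^2(Q_s+t\Theta)+o(d^2)$$
in $C^4$ on compact subsets of $\mathbb R^4\setminus\mathbb Ze_1$. So the same identity holds on Euclidean space for the field
$$\mathcal W(x)=U_s+t\sum_{j\in\mathbb Z}|x-je_1|^{-4}\,\tau_{x-je_1}^*W_j .$$

Reflections exchange the two halves of a Weyl tensor, and $c\ne0$. So both halves occur among the $W_j$, and each of $\mathcal W^\pm$ has a pole. Both are analytic on a connected set. Hence $|\mathcal W^+|^2|\mathcal W^-|^2\not\equiv0$.

Now suppose $\mathcal T\equiv0$. Take $x=ye_1$ with $0<y<1$. By (G4), $U_s\notin\operatorname{span}\{\tau^*W_j\}$ for $s$ near $0$, so $\mathcal W(x)\ne0$. The vector $V$ at $x$ is $H'$-invariant, so $V=v_1e_1$. By (6.1), contraction with $e_1$ is injective on Weyl tensors. Then (2.4) gives
$$2t\sum_j(y-j)^{-5}\tau^*W_j=v_1\Big(U_s+t\sum_j(y-j)^{-4}\tau^*W_j\Big).$$
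This forces $v_1=0$. So the left side vanishes for every $y\in(0,1)$, which is false as $y\to0$. The metrics are therefore strict for all large $N$.

### 6.3 Scalar curvature

Suppose $g_0$ and $g_Z$ have positive Yamabe constants. Put $E_g(u)=\int6|\nabla u|^2+Ru^2$. The inequality
$$E(u)\gtrsim\int|\nabla u|^2+\rho^{-2}u^2 \tag{6.2}$$
holds on $(M,g_s)$ uniformly in $N$, by Hardy's inequality for the codimension-three submanifold $\mathcal C$. It also holds for compactly supported $u$ on $(\hat Z,\hat g_t)$. This follows from conformal invariance, Hardy's inequality at $z$, and the bound $|R|\lesssim\rho^{-2}$.

Inequality (6.2) is scale invariant, and it is stable under changes of metric that are small in $[\,\cdot\,]$. By (5.5), it holds for $g$ when $u$ is supported in $\{\rho\le d^{5/4}\}$ or in $\{\rho\ge d^{7/4}\}$.

Choose $\chi_1,\chi_2$ supported in these two sets, with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_i|\lesssim(\rho|\log d|)^{-1}$. For large $N$,
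$$E_g(u)=\sum_iE_g(\chi_iu)-6\sum_i\int|\nabla\chi_i|^2u^2\gtrsim\int\rho^{-2}u^2 .$$
So the conformal Laplacian is positive, and the conformal class contains a smooth metric of positive scalar curvature. This proves Theorem 3.1. ∎

## 7. The building blocks

An $H_2$-invariant Weyl tensor is diagonal in the basis $e_1\wedge e_i\pm*(e_1\wedge e_i)$, $i=2,3,4$. We write it as a pair $(w^+,w^-)$ of triples of eigenvalues. Both $\tau$ and $\operatorname{diag}(1,1,1,-1)$ exchange $w^+$ and $w^-$. Put
$$u_1=(2,-1,-1),\qquad u_2=(-1,2,-1),\qquad u_3=(-1,-1,2).$$
Then $u_i\cdot u_j=-3$ for $i\ne j$.

Up to positive factors, the Weyl tensor of $S^2\times S^2$ or $\mathbb{RP}^2\times\mathbb{RP}^2$ is $(u_i,u_i)$, and that of $\mathbb{CP}^2$ is $(u_i,0)$. The index $i$ is determined by the choice of adapted frame. In each such frame the isotropy group contains $H_2$. For $S^2\times S^2$ with $i=1$, it contains every $H_m$.

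### 7.1 Rigid blocks

**Lemma 7.1.** *A Kähler–Einstein surface with $\mathrm{Ric}=\kappa g$, $\kappa>0$, and $H^1(T^{1,0})=0$ is nondegenerate. In particular, $S^2\times S^2$, $\mathbb{CP}^2$ and $\mathbb{CP}^2\#3\overline{\mathbb{CP}}{}^2$ are nondegenerate, and so is the quotient $\mathbb{RP}^2\times\mathbb{RP}^2$.*

*Proof.* On TT tensors, $L_g=-\frac14(\Delta_L-2\kappa)(\Delta_L-\frac43\kappa)$, where $\Delta_L=\nabla^*\nabla+\cdots$ is the Lichnerowicz Laplacian [GV1]. So it suffices to exclude TT eigentensors $h$ with eigenvalue $2\kappa$ or $\frac43\kappa$.

The operator $\Delta_L$ preserves the splitting into $J$-invariant and $J$-anti-invariant tensors. On the latter, $\Delta_L-2\kappa$ is a positive multiple of the $\bar\partial$-Laplacian on $T^{1,0}$-valued $(0,1)$-forms. On the former, $\Delta_L$ is the Hodge Laplacian acting on $h(J\cdot,\cdot)$ [Be, Ch. 12].

Since $H^1(T^{1,0})=0$, the anti-invariant part of $h$ vanishes. Then $h(J\cdot,\cdot)$ is a coclosed anti-self-dual form, hence harmonic. Its eigenvalue is positive, so $h=0$. ∎

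The following data satisfy (G1)–(G4) in the rigid case, with $H=H_2$. We take $\vartheta=1$ except in (ii).

**(i)** Let $M=Z=S^2\times S^2$, with $T_u$ rotating the first factor along a great circle. Then $U_0\propto(u_1,u_1)$. Take $W\propto(u_2,u_2)$. Then $a<0<c$, and $U_0$ is not a multiple of $W$.

**(ii)** Keep the same $M$, and let $\vartheta$ be a reflection of the second factor. Take $Z=\mathbb{CP}^2$ with $W\propto(u_2,0)$. Then $a<0$ and $c=|W|^2\sum_{j\text{ odd}}j^{-4}>0$. The tensor $U_0$ is not in the span of $(u_2,0)$ and $(0,u_2)$.

**(iii)** Let $M=\mathbb{CP}^2$ and $p=[1:0:0]$. Let $T_u$ be the real rotation of the first two homogeneous coordinates. The group $H_2$ is generated by the coordinate sign changes and complex conjugation. We have $\ell=\pi$, $T_\pi\in H_2$ and $U_0\propto(u_1,0)$. Take $Z=S^2\times S^2$ or $\mathbb{RP}^2\times\mathbb{RP}^2$, with $W\propto(u_2,u_2)$. Condition (G4) holds as in (i).

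**(iv)** Let $M=\mathbb{CP}^2\#3\overline{\mathbb{CP}}{}^2$ with its toric Kähler–Einstein metric. This metric is invariant under the dihedral group of the hexagon and under complex conjugation ([BS]; see also [Oz, §2]).

Let $p$ be the identity of $(\mathbb C^*)^2$. Let $T_u$ be the circle in the compact torus along a mirror line of the hexagon. Take $e_1,e_3$ tangent to the compact torus, $e_2=Je_1$ and $e_4=Je_3$. The mirror reflection, the rotation by $\pi$, and conjugation generate $H_2$.

The rotation of order three fixes $e_1\wedge e_3+e_2\wedge e_4\in\Lambda^-$ and rotates its orthogonal complement in $\Lambda^-$ with order three. So $U_0=(c_1u_1,c_2u_2)$ with $c_1>0$. The three numbers $(c_1u_1+c_2u_2)\cdot u_i$ sum to zero and are not all zero. Choose $i$ for which the number is negative, and take $Z=S^2\times S^2$ with $W\propto(u_i,u_i)$. Since $c_1u_1\ne c_2u_2$, the tensor $U_0$ is not a multiple of $W$.

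### 7.2 LeBrun metrics on $m\mathbb{CP}^2$ for $m\ge3$

Let $q_1,\dots,q_m$ be distinct points of hyperbolic space $(\mathbb H^3,g_{\mathbb H})$. Put
$$V=1+\tfrac12\sum_i\big(\coth\operatorname{dist}(\cdot,q_i)-1\big).$$
Let $\omega$ be a connection form of period $2\pi$, with curvature $*dV$, on a circle bundle over $\mathbb H^3\setminus\{q_i\}$.

LeBrun [L1] proved that the conformal class of $Vg_{\mathbb H}+V^{-1}\omega^2$ extends to a self-dual class of positive Yamabe constant on $m\mathbb{CP}^2$. This class is the one-point compactification of a scalar-flat Kähler asymptotically Euclidean metric. The circle action fixes $m$ points, lying over the $q_i$, and a sphere of self-intersection $m$, lying over $\partial\mathbb H^3$. The construction depends smoothly on the $q_i$. For $m=0$ and $m=1$ it gives the standard $S^4$ and $\mathbb{CP}^2$.

**Verification of (G1).** Use normal coordinates $(x_2,x_3,x_4)$ at a point $o\in\mathbb H^3$. Place the $q_i$ at the vertices of a regular $m$-gon of radius $r$ about $o$ in the plane $x_2=0$, with one vertex on the $x_3$-axis. Let $\mathcal C$ be the fibre over $o$, let $p\in\mathcal C$, and let $T_u$ be the circle action.

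Each isometry $A$ of $\mathbb H^3$ that preserves the polygon has a unique lift that fixes $p$ and sends $\omega$ to $(\det A)\omega$. This lift acts at $p$ by $\det A\oplus A$. The lifts form the group $H_m$. Choose $G$-invariant representatives of the conformal classes for which $\mathcal C$ has length $2\pi$. As $r$ varies, they form a smooth family on a fixed $G$-manifold.

**Verification of (G2).** At a self-dual metric, the signature formula shows that the Hessian of the Weyl energy is a positive multiple of $\|DW^-(h)\|_{L^2}^2$. So $\mathcal H(g)$ is the first cohomology of the elliptic deformation complex
$$\Gamma(TM)\xrightarrow{\,K\,}\Gamma(S_0^2T^*M)\xrightarrow{DW^-}\Gamma(S_0^2\Lambda^-).$$
The second cohomology vanishes for compactified scalar-flat Kähler ALE surfaces [LM, Thm. 4.2].

Apply the fixed point formula [AS] to the $S^1$-index. The $m$ isolated fixed points have identical contributions, and the contribution of the sphere is affine in its normal Euler number. So the multiplicity of the trivial representation in the index is an affine function of $m$.

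For $S^4$ and $\mathbb{CP}^2$, the first and second cohomology vanish. The centralizers of the circle in $\mathfrak{so}(5,1)$ and $\mathfrak{su}(3)$ have dimensions $7$ and $4$. The multiplicity is therefore $7-3m$.

An $S^1$-invariant conformal Killing field projects to a conformal Killing field of the ball $\mathbb H^3$, which extends over the $q_i$ by Liouville's theorem. The projection is tangent to the boundary, so it is a hyperbolic Killing field. It vanishes at the non-collinear points $q_i$, so it is zero. The original field is then vertical, and hence a constant multiple of the generator. Thus
$$\dim\mathcal H(g)^{S^1}=3m-6 .$$

Moving the points defines a $G$-equivariant linear map
$$\Psi:\bigoplus_iT_{q_i}\mathbb H^3\to\mathcal H(g)^{S^1}.$$
Suppose $\Psi(\dot q)=0$. Then the corresponding family of manifolds has an $S^1$-invariant lift of the parameter direction that preserves the conformal structure to first order. This lift is tangent to the fixed locus. As above, it projects to a hyperbolic Killing field, whose value at $q_i$ is now $\dot q_i$.

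Hence $\dim\ker\Psi\le6$, and $\Psi$ is onto. Up to scale, the only $G$-invariant motion of the points is the radial one. It changes their mutual distances, so it is not in $\ker\Psi$. This proves (G2) at every radius.

**Verification of (G4).** Take $Z=S^2\times S^2$ with $W\propto(u_1,u_1)$. Then $c>0$, and $a$ is a positive constant times the component $U_{1212}$.

At $o$ we have $dV=0$, and hence $d\omega=0$. The conformal metric $g_{\mathbb H}+V^{-2}\omega^2$ therefore has the following sectional curvatures at $p$:
$$K_{1i}=V_{ii}/V,\qquad K_{ij}=-1\qquad(i,j\ge2).$$
Its scalar curvature at $p$ is $-6$, since $V$ is harmonic. So its Weyl component is
$$\tfrac12(K_{12}+K_{34})-\tfrac1{12}R=\frac{V_{22}}{2V}.$$
Giving $\mathcal C$ length $2\pi$ multiplies the metric at $p$ by $V^2$. Hence $U_{1212}=V_{22}/(2V^3)$.

Put $y=\coth r\in(1,\infty)$ and $\gamma=1-2/m\in(0,1)$. At $o$,
$$V=\tfrac m2(y-\gamma),\qquad V_{22}=-\tfrac m2\,y(y^2-1).$$
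Therefore
$$U_{1212}=-\frac2{m^2}\,\frac{y^3-y}{(y-\gamma)^3}<0,\qquad\frac{d}{dy}U_{1212}=\frac2{m^2}\,\frac{3\gamma y^2-2y-\gamma}{(y-\gamma)^4}.$$
The last numerator is negative at $y=1$, so it has a simple root $y_*>1$. Let $r_*$ be the corresponding radius, and put $s=r-r_*$. Then $a(0)<0$, $a'(0)=0$ and $a''(0)\ne0$. Finally, $U_0$ is nonzero and has only one nonzero half, so it is not a multiple of $W$.

Thus Theorem 3.1 applies, in the family case, to $M=m\mathbb{CP}^2$ and $Z=S^2\times S^2$ for every $m\ge3$.

## 8. Proofs of the main theorems

**Proof of Theorem A.** By Theorem 3.1 and Section 7, strict Bach-flat metrics of positive scalar curvature exist on $X_0\#n(S^2\times S^2)$ for all large $n$, for each $X_0$ in this table.

| $X_0$ | Type | Absolute signature | Data |
|---|---|---|---|
| $S^2\times S^2$ | spin | $0$ | (i) |
| $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ | non-spin | $0$ | (ii) |
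| $\mathbb{CP}^2$ | non-spin | $1$ | (iii) |
| $\mathbb{CP}^2\#3\overline{\mathbb{CP}}{}^2$ | non-spin | $2$ | (iv) |
| $m\mathbb{CP}^2$, $m\ge3$ | non-spin | $m$ | §7.2 |

The second row uses the diffeomorphism $(S^2\times S^2)\#\mathbb{CP}^2\cong2\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$.

Up to orientation, $X$ has the same type and signature as some $X_0$ in the table. Indefinite unimodular forms are classified by rank, type and signature. So $X$ and $X_0$ have isomorphic intersection forms after copies of $S^2\times S^2$ are added to each. By Wall's theorem [Wa], they become diffeomorphic after further copies are added. ∎

**Proof of Theorem B.** By (iii), the manifold $\mathbb{CP}^2\#N(\mathbb{RP}^2\times\mathbb{RP}^2)$ has a strict Bach-flat metric of positive scalar curvature for large $N$. Its fundamental group is a free product of $N$ copies of $\mathbb Z_2^2$. Map each copy identically to $\mathbb Z_2^2$, and lift the metric to the corresponding fourfold cover.

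The orientation character factors through this homomorphism, so the cover is orientable. It consists of four copies of $\mathbb{CP}^2$, two of each orientation, and $N$ copies of $S^2\times S^2$. These are joined according to the complete bipartite graph $K_{4,N}$, whose first Betti number is $3N-3$. So the cover is the manifold in the statement.

Its Euler characteristic is $12-4N<0$. By the Gauss–Bonnet formula, it has no Einstein metric.

Its signature is zero, so a half conformally flat metric on it would be conformally flat. The developing map would then immerse the simply connected subset $\mathbb{CP}^2\setminus B^4$ in $S^4$. This is impossible, because that subset is not spin. ∎
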